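# Brownian motion on manifolds with maximal bottom spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Cheng, the spectrum of a complete $n$-manifold with $\operatorname{Ric}\ge-(n-1)$ begins no higher than that of hyperbolic space. The manifolds that attain this bound are the Riemannian counterparts of infinite Ramanujan graphs. Their geometry was determined by Li and J. Wang when they have more than one end, and by X. Wang when they are universal covers of closed manifolds. We assume neither, and show that every such manifold, as seen from Brownian motion, converges a.s. to hyperbolic space. The result is stable: if Cheng's bound is nearly attained, then Brownian motion spends nearly all of its time at the centers of large, nearly hyperbolic balls. We also identify the Poisson boundary in the case of equality. In particular, the space of bounded harmonic functions then has infinite dimension.

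*MSC.* Primary 58J65, 58J50; secondary 53C24, 60J50.

*Key words.* Bottom of the spectrum, Ricci curvature, Poisson boundary, Ramanujan graphs.

## 1. Introduction

The *bottom of the spectrum* of a complete Riemannian manifold $M$ is
$$\lambda_0(M):=\inf_{0\ne f\in C_c^\infty(M)}\frac{\int|\nabla f|^2}{\int f^2}.$$
It is the exponential decay rate of the heat kernel, so it does for Brownian motion what the spectral radius does for simple random walk.

Among infinite $d$-regular graphs, the tree has the least spectral radius, and the graphs that tie with it are called Ramanujan. Kesten (1959) proved that an infinite Ramanujan Cayley graph is a tree. Abért, Glasner and Virág (2016) proved the same for unimodular random graphs. Without homogeneity there are many Ramanujan graphs. Nevertheless, Lyons and Peres (2015) showed that random walk can hardly tell any of them from the tree: it spends a vanishing fraction of its time in nontrivial cycles.

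For $n$-dimensional manifolds, the role of the degree is played by the bound
$$\operatorname{Ric}\ge-(n-1),\tag{1.1}$$
and that of the tree by hyperbolic space $\mathbb H^n$. Cheng (1975) proved that (1.1) implies
$$\lambda_0(M)\le\lambda_0(\mathbb H^n)=(n-1)^2/4.$$
Call $M$ *extremal* if it satisfies (1.1) and equality holds here. We ask what extremal manifolds look like.

There are many of them. A hyperbolic manifold is extremal iff its critical exponent is at most $(n-1)/2$; see Sullivan (1987). By Lee (1995), every conformally compact Einstein manifold whose conformal infinity has nonnegative Yamabe invariant is extremal. So is $\mathbb R\times N$ with metric $dt^2+e^{2t}g_N$, whenever $N$ is closed and has nonnegative Ricci curvature.

Li and Wang (2001, 2002) showed that for $n\ge3$, an extremal manifold with more than one end is a warped product. The counterpart of Kesten's theorem is due to Wang (2008): an extremal manifold that is the universal cover of a closed manifold is $\mathbb H^n$. Ledrappier and Wang (2010) extended this to volume entropy; see also Liu (2011). Chen, Rong and Xu (2019) proved stability when the closed manifold has bounded diameter. For general extremal manifolds, Li and Wang (2001) bounded the volume growth from below, and Mari, Ranieri, Sampaio and Vitório (2025) showed that the spectrum is a half-line.

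Wang (2008) asked whether some mechanism more general than a second end forces an extremal manifold to split. We show that an asymptotic form of rigidity holds with no further hypothesis.

Let $V(r)$ be the volume of a ball of radius $r$ in $\mathbb H^n$, and put
$$\theta_r(x):=\frac{\operatorname{vol}B(x,r)}{V(r)},\qquad \Theta(x):=\lim_{r\to\infty}\theta_r(x).$$
By the Bishop–Gromov inequality, $\theta_r(x)$ is at most 1 and is nonincreasing in $r$. If $\theta_r(x)$ is close to 1, then $B(x,r/2)$ is Gromov–Hausdorff close to a hyperbolic ball [Cheeger and Colding (1996, 1997)]. Let $X=\langle X_t;\,t\ge0\rangle$ be Brownian motion on $M$, started anywhere.

**Theorem 1.1.** *If $M$ is extremal, then $\Theta(X_t)\to1$ a.s. as $t\to\infty$. Consequently, $(M,X_t)$ converges a.s. to $\mathbb H^n$ in the pointed Gromov–Hausdorff sense.*

Thus, the balls about $X_t$ acquire hyperbolic volume at all radii simultaneously. This fails along general sequences that tend to infinity, as the cusp of $\mathbb R\times N$ shows.

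Our second result says that departing from hyperbolic geometry with positive frequency lowers $\lambda_0$ by a definite amount. No lower bound on the volumes of unit balls is assumed.

**Theorem 1.2.** *For all $R,\varepsilon>0$, there is $\delta=\delta(n,R,\varepsilon)>0$ with the following property. If $M$ satisfies (1.1) and $\lambda_0(M)\ge(n-1)^2/4-\delta$, then a.s.*
$$\limsup_{T\to\infty}\frac1T\,\bigl|\{t\le T;\ \theta_R(X_t)\le1-\varepsilon\}\bigr|\le\varepsilon.$$

The proof uses compactness, so it gives no explicit value of $\delta$.

Positivity of $\lambda_0$ does not by itself produce nonconstant bounded harmonic functions. See Benjamini and Cao (1996), and for graphs, Benjamini and Kozma (2010). Extremality does produce them, and we can describe them all. Let $G$ be the Green function of $M$.

**Theorem 1.3.** *Let $M$ be extremal and $o\in M$. Then a.s. the functions $d(\cdot,X_t)-d(o,X_t)$ converge locally uniformly to a horofunction $b$, and $e^{(n-1)d(o,X_t)}G(o,X_t)$ converges to a limit in $(0,\infty)$. The law of $b$ has no atoms, and the bounded harmonic functions on $M$ are exactly the functions $x\mapsto\mathbf E_x[F(b)]$ with $F$ bounded and Borel.*

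A regular graph is covered by the tree, and Lyons and Peres compare the two by means of the cogrowth formula. A manifold satisfying (1.1) need not be covered by $\mathbb H^n$, so we take another route. First, we show that $\Theta$ is subharmonic, whence $\Theta(X_t)$ converges. Second, we use extremality to show that the limit is positive. Third, we prove that where $\Theta$ is positive and nearly constant on a large ball, the manifold is nearly hyperbolic.

Section 2 contains the first two steps. Section 3 contains the third, and illustrates it with a proof of Wang's theorem. Theorems 1.1 and 1.2 are proved in Section 4, and Theorem 1.3 in Section 5.

Throughout, $(M,g)$ is complete, connected, without boundary, of dimension $n\ge2$, and satisfies (1.1). We write
$$h:=n-1,\qquad d_y:=d(\cdot,y),\qquad v(x):=\operatorname{vol}B(x,1).$$
Positive constants $c,C$ depend only on $n$ unless we say otherwise. Inequalities for $\Delta$ are meant in the sense of distributions. Brownian motion has generator $\Delta$ and semigroup $P_t$, and by (1.1) it does not explode. Hence, if $w$ is bounded and continuous and $\Delta w\ge-a$, then $w(X_t)+at$ is a submartingale.

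## 2. The volume ratio at infinity

By the Bishop–Gromov theorem, the image of the volume under $d_x$ is
$$\alpha_x(r)\,dV(r),\qquad dV(r)=\omega\sinh^hr\,dr,\tag{2.1}$$
where $\omega$ is the area of the unit $(n-1)$-sphere and $\alpha_x$ is nonincreasing, with $\alpha_x(0+)=1$ and $\alpha_x(\infty)=\Theta(x)$. The same theorem gives, in turn,
$$\operatorname{vol}B(x,r)\le Ce^{hr}v(x),\qquad v(x)\le Ce^{hd(x,y)}v(y),\qquad\int_{B(x,r)}\frac1v\le Ce^{2hr}.\tag{2.2}$$

Laplacian comparison says that $\Delta\cosh d_y\le n\cosh d_y$. By the chain rule, for $s>0$,
$$\Delta\cosh^{-s}d_y\ge s(s-h)\cosh^{-s}d_y-s(s+1)\cosh^{-s-2}d_y.\tag{2.3}$$
For $s>h$, put $z_s:=\int_0^\infty\cosh^{-s}r\,dV(r)$. In $\mathbb H^n$, (2.3) is an equality, and integrating it yields
$$(s-h)z_s=(s+1)z_{s+2}.\tag{2.4}$$
In the manner of Patterson (1976), define for measurable $\psi\ge0$
$$K_s\psi(x):=\frac1{z_s}\int_M\frac{\psi(y)}{\cosh^sd(x,y)}\,dy.$$
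When this is finite, differentiation together with (2.3) and (2.4) gives
$$|\nabla K_s\psi|\le sK_s\psi,\qquad\Delta K_s\psi\ge s(s-h)(K_s\psi-K_{s+2}\psi).\tag{2.5}$$
By (2.1), we have $\Theta\le K_s1\le1$, and $K_s1\to\Theta$ as $s\downarrow h$.

**Lemma 2.1.** *If $0\le\psi\le1$, then along some sequence $s\downarrow h$, the functions $K_s\psi$ converge locally uniformly to a subharmonic function. In particular, $\Theta$ is subharmonic.*

*Proof.* For $s\le h+1$, these functions are uniformly bounded and uniformly Lipschitz, and $\Delta K_s\psi\ge-s(s-h)$. ∎

It follows that $\Theta_\infty:=\lim_{t\to\infty}\Theta(X_t)$ exists a.s.

We shall use $\lambda_0$ through the following consequence of integration by parts. If $w$ is $C^2$, $f$ is Lipschitz, and $fw$ vanishes on the boundary of a smooth bounded domain, then on that domain,
$$\lambda_0\int f^2w^2\le\int|\nabla(fw)|^2=\int|\nabla f|^2w^2-\int f^2w\,\Delta w.\tag{2.6}$$
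Our usual choice is $f:=\cosh^{-s/2}d_x$, for which
$$|\nabla f|^2=\frac{s^2}4\bigl(\cosh^{-s}d_x-\cosh^{-s-2}d_x\bigr).\tag{2.7}$$

The volume estimate of Li and Wang (2001) shows that $\Theta>0$ on an extremal manifold. We need more: Brownian motion must not escape through ever thinner regions.

**Lemma 2.2.** *If $M$ is extremal, then $\Theta_\infty>0$ a.s.*

*Proof.* The function $u(x):=\mathbf P_x[\Theta_\infty=0]$ is harmonic, and $u(X_t)\to\mathbf 1_{[\Theta_\infty=0]}$ a.s.

We claim that $K_su\le u$ for $s>h$. Put $k:=\cosh^{-s}d_x$. Let $\Phi$ be smooth and convex, vanish near 0, and satisfy $0\le\Phi'\le1$. Then $\Phi(k)$ has compact support, so
$$0=\int u\,\Delta\Phi(k)\ge\int u\,\Phi'(k)\bigl(s(s-h)\cosh^{-s}d_x-s(s+1)\cosh^{-s-2}d_x\bigr).$$
Letting $\Phi'\uparrow1$ on $(0,1]$ gives $K_su(x)\le K_{s+2}u(x)$. Since $K_su(x)\to u(x)$ as $s\to\infty$, the claim follows by iteration.

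Let $w$ be a subharmonic limit of $K_su$, as in Lemma 2.1. Then $0\le w\le\min\{u,\Theta\}$. Thus $w(X_t)$ is a bounded nonnegative submartingale that tends to 0 a.s., whence $w\equiv0$.

Now apply (2.6) to $u$ and $(\cosh^{-s/2}d_x-a)^+$, and let $a\downarrow0$. With $\lambda_0=h^2/4$, (2.7) and (2.4) give
$$K_{s+2}(u^2)\le\frac{(s+h)(s+1)}{s^2}\,K_s(u^2)\le4K_su.$$
In the limit, $K_{h+2}(u^2)\le4w=0$. Therefore $u\equiv0$. ∎

Extremality also prevents volume from being lost at large radii.

**Lemma 2.3.** *Let $M$ be extremal and $x_j\in M$. If $\theta_R(x_j)\to1$ for every $R$, then $\Theta(x_j)\to1$.*

*Proof.* Let $L>2R$. Let $\zeta$ rise linearly from 0 to 1 on $[R,2R]$, equal 1 on $[2R,L]$, fall linearly to 0 on $[L,2L]$, and vanish elsewhere. Testing $\lambda_0=h^2/4$ with $\zeta(d_x)e^{-hd_x/2}$ and using (2.1), we get
$$0\le\int_0^\infty\bigl(\zeta'(r)^2-h\zeta(r)\zeta'(r)\bigr)(1-e^{-2r})^h\alpha_x(r)\,dr.$$
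The interval $[R,2R]$ contributes at most $1/R-(h/2)(1-e^{-2R})^h\alpha_x(2R)$. The contribution of $[L,2L]$ tends to $h\Theta(x)/2$ as $L\to\infty$. Hence,
$$\Theta(x)\ge(1-e^{-2R})^h\alpha_x(2R)-\frac2{hR}.$$
Since $\theta_{3R}(x_j)\to1$, we have $\alpha_{x_j}(2R)\to1$. Let $j\to\infty$ and then $R\to\infty$. ∎

## 3. Wang's theorem

In $\mathbb H^n$, the Poisson kernels are limits of multiples of $\cosh^{-h}d_y$ as $y\to\infty$, and they average to a constant. The next proposition is a local and stable converse.

**Proposition 3.1.** *For all $R,\varepsilon>0$, there is $\eta=\eta(n,R,\varepsilon)\in(0,1)$ with the following property. Let $|s-h|\le\eta$, let $\mu$ be a Borel measure on $M$, and put $F:=\int\cosh^{-s}d_y\,\mu(dy)$. Suppose that $0<F(p)<\infty$ and*
$$\mu\bigl(B(p,1/\eta)\bigr)\le\eta F(p),\qquad\sup_{B(p,1/\eta)}|F-F(p)|\le\eta F(p).$$
*Then $\theta_R(p)>1-\varepsilon$.*

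Before proving this, we deduce the theorem of Wang (2008). Let $M$ be extremal, with an isometry group that acts cocompactly. Then the subharmonic function $\Theta$ attains its maximum, so it is constant. It is positive by Lemma 2.2. Applying the proposition to $F=K_s1$ as $s\downarrow h$ gives $\theta_R\equiv1$ for all $R$, that is, $M=\mathbb H^n$.

The equation $\nabla^2f=fg$ is central to the rigidity arguments of Wang (2008) and Ledrappier and Wang (2010). We obtain it approximately by the method of Cheeger and Colding, as Chen, Rong and Xu (2019) do for universal covers. We then average the approximate solutions to recover $\cosh d_p$. This excludes collapse without the help of a group action.

We use the following results of Cheeger and Colding; (A) and (B) are from their 1996 paper, and (C) is from their 1997 paper.

(A) *Cutoff functions.* For all $p$ and $r$, there is $\chi\in C_c^\infty(B(p,2r))$ with $0\le\chi\le1$, $\chi=1$ on $B(p,r)$, and $|\Delta\chi|\le C(n,r)$.

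(B) *Segment inequality.* Let $\gamma_{xz}$ denote a minimal geodesic from $x$ to $z$. If $A_1,A_2\subseteq B(p,2r)$ and $e\ge0$, then
$$\int_{A_1\times A_2}\int_{\gamma_{xz}}e\le C(n,r)(\operatorname{vol}A_1+\operatorname{vol}A_2)\int_{B(p,4r)}e.$$

(C) *Limits.* Every sequence $(M_j,p_j,\operatorname{vol}/v(p_j))$ satisfying (1.1) has a subsequence that converges in the pointed measured Gromov–Hausdorff sense, say to $(Y,p,m)$. If $\liminf v(p_j)=0$, then $\mathcal H^n(Y)=0$. Otherwise, $\operatorname{vol}B(x_j,r)\to\mathcal H^n(B(x,r))$ whenever $x_j\to x$, and $\lim_{r\to0}\mathcal H^n(B(x,r))/V(r)=1$ for a dense set of $x$.

*Proof of Proposition 3.1.* Consider data $(M_j,p_j,s_j,\mu_j)$ that satisfy the hypotheses with $\eta_j\to0$. It suffices to show that $\theta_R(p_j)\to1$ along a subsequence. We drop the index $j$, scale $\mu$ so that $F(p)=1$, and write $m:=\operatorname{vol}/v(p)$. Fix $r\ge1$; constants may depend on $r$.

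Put
$$f_y:=\frac{\cosh d_y}{\cosh d_y(p)},\qquad a_y:=\cosh^{-2}d_y(p),\qquad\pi(dy):=\cosh^{-s}d_y(p)\,\mu(dy).$$
Then $\pi$ is a probability measure, $F=\int f_y^{-s}\,d\pi$, and $\int a_y\,d\pi\to0$. Also,
$$|\log f_y|\le d_p,\qquad|\nabla f_y|^2=f_y^2-a_y\quad\text{a.e.}$$
By Laplacian comparison, there is a nonnegative measure $\tau_y$ such that
$$\int\chi\,d\tau_y=\int(n\chi-\Delta\chi)f_y\,dm\qquad\text{for all }\chi\in C_c^\infty(M).$$

*Step 1: The measures $\tau_y$ are small on average.* For $\chi$ as in (A), the chain rule gives
$$\int(F-1)\Delta\chi\,dm=s(s-h)\int\chi F\,dm-s(s+1)\iint\chi a_yf_y^{-s-2}\,dm\,d\pi+s\iint\chi f_y^{-s-1}\,d\tau_y\,d\pi.$$
The left side and the first two terms on the right tend to 0. Hence, for every $r$,
$$\int\tau_y(B(p,r))\,\pi(dy)\to0.\tag{3.1}$$

*Step 2: The function $\varphi:=\int f_y\,d\pi$ satisfies*
$$\sup_{B(p,r)}|\varphi-\cosh d_p|\to0.\tag{3.2}$$
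Write $B:=B(p,8r)$. On $B$, the function $\varphi$ is $C$-Lipschitz. Taylor's formula in the variable $\log f_y$ gives $|f_y-1+(f_y^{-s}-1)/s|\le Cd_p^2$ there, so
$$|\varphi-1|\le Cd_p^2+|F-1|/s\qquad\text{on }B.\tag{3.3}$$

Let $u_y$ solve $\Delta u_y=nu_y$ in $B$ with $w_y:=f_y-u_y\in H_0^1(B)$. The maximum principle gives $0\le u_y\le C$, so $|w_y|\le C$. Therefore,
$$\int_B(|\nabla w_y|^2+nw_y^2)\,dm=\int_B\bigl(\langle\nabla f_y,\nabla w_y\rangle+nf_yw_y\bigr)\,dm\le C\tau_y(B).\tag{3.4}$$
Bochner's formula and (1.1) yield
$$\tfrac12\Delta\bigl(|\nabla u_y|^2-u_y^2\bigr)\ge|\nabla^2u_y|^2-nu_y^2=|\nabla^2u_y-u_yg|^2.$$
Integrate this against a cutoff function from (A), and compare $u_y$ with $f_y$ by (3.4):
$$\int_{B(p,4r)}|\nabla^2u_y-u_yg|^2\,dm\le C\int_B\bigl||\nabla u_y|^2-u_y^2\bigr|\,dm\le C\bigl(a_y+\tau_y(B)^{1/2}+\tau_y(B)\bigr).$$
By interior estimates, $u:=\int u_y\,d\pi$ is smooth in $B$ and may be differentiated under the integral sign. The last display, (3.4), (3.1) and the Cauchy–Schwarz inequality show that
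$$e:=|\nabla^2u-ug|+|u-\varphi|\quad\text{satisfies}\quad\int_{B(p,4r)}e\,dm\to0.$$

Take any points $q=q_j\in B(p,r)$, and pass to a subsequence along which $d(p,q)\to\ell$. We must show that $\varphi(q)\to\cosh\ell$, which is clear if $\ell=0$.

Suppose that $\ell>0$. For $\rho\le1$, the balls of radius $\rho$ about $p$ and $q$ have $m$-measure at least $c(n,r,\rho)$. Apply (B) to them, with $\rho\to0$ slowly enough. We obtain unit-speed minimal geodesics $\gamma$ with $\int_\gamma e\to0$, whose endpoints are at distances tending to 0 from $p$ and $q$, respectively.

Let $\Phi$ be any subsequential limit on $[0,\ell)$ of the uniformly Lipschitz functions $\varphi\circ\gamma$. For $\zeta\in C_c^\infty(0,\ell)$,
$$\int(\zeta''-\zeta)\Phi=\lim\int(\zeta''-\zeta)\,u\circ\gamma=\lim\int\zeta\cdot(\nabla^2u-ug)(\gamma',\gamma')=0.$$
Thus $\Phi''=\Phi$. By (3.3), $|\Phi(t)-1|\le Ct^2$, so $\Phi=\cosh$. This proves (3.2).

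*Step 3: Balls about $p$ grow at the hyperbolic rate.* Note that $f_p=\cosh d_p$. For $\chi$ as in (A), (3.1) and (3.2) give
$$\int\chi\,d\tau_p=\int(n\chi-\Delta\chi)(\cosh d_p-\varphi)\,dm+\iint\chi\,d\tau_y\,d\pi\to0.$$
On the other hand, for Lipschitz $\zeta$ of compact support, (2.1) gives
$$v(p)\int\zeta(d_p)\,d\tau_p=\omega\int(\zeta\sinh^n)'\,\alpha_p\,dt=\omega\int\zeta\sinh^n\,d(-\alpha_p).$$
Now $V\le\omega\sinh^n$, and
$$\operatorname{vol}B(p,\rho)=\Theta(p)V(\rho)+\int V(t\wedge\rho)\,d(-\alpha_p)(t).$$
It follows that for $0<\rho<r$,
$$0\le\frac{m(B(p,\rho))}{V(\rho)}-\frac{m(B(p,r))}{V(r)}\le\frac1{v(p)V(\rho)}\int_{(0,r)}V\,d(-\alpha_p)\le\frac{\tau_p(B(p,r))}{V(\rho)}\to0.\tag{3.5}$$

*Step 4: There is no collapse.* Pass to a limit $(Y,p,m)$ as in (C). Our hypotheses continue to hold, with other $\eta_j\to0$, if the points $p_j$ are moved a bounded distance. Hence (3.5) shows that for every $x\in Y$, the ratio $m(B(x,r))/V(r)$ does not depend on $r$.

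In particular, $m(B(x,\rho))\le C\rho^n$ for $x\in B(p,1)$ and $\rho\le1$. The mass distribution principle gives $\mathcal H^n(Y)>0$. By (C), volumes converge and $m$ is a multiple of $\mathcal H^n$. Letting $r\to0$ in the constant ratio shows that $\mathcal H^n(B(x,r))=V(r)$ for all $r$ and a dense set of $x$, and therefore for $x=p$. Thus $\theta_R(p_j)\to1$. ∎

## 4. Proofs of Theorems 1.1 and 1.2

In probabilistic terms, Proposition 3.1 says that $K_s\psi(X_t)$ gains a definite amount of variance whenever it is not small and the geometry near $X_t$ is not hyperbolic.

**Lemma 4.1.** *For all $A,R,\varepsilon>0$, there are $c_1>0$ and $s_1\in(h,h+1]$, depending only on $n,A,R,\varepsilon$, with the following property. Suppose that $0\le\psi\le A/v$ and that $K_s\psi\le A$ for all $s\in(h,h+3]$. Then for $s\in(h,s_1)$, the function $Q:=K_s\psi$ satisfies*
$$P_1(Q^2)-Q^2\ge c_1\mathbf 1_{[Q>\varepsilon,\ \theta_R\le1-\varepsilon]}-2A^2s(s-h).$$

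*Proof.* By (2.5), $Q$ is $nA$-Lipschitz and $P_1Q-Q\ge-As(s-h)$. Therefore,
$$P_1(Q^2)(x)-Q(x)^2\ge\mathbf E_x\bigl[(Q(X_1)-Q(x))^2\bigr]-2A^2s(s-h).$$

Suppose that $Q(x)>\varepsilon$ and $\theta_R(x)\le1-\varepsilon$. Let $\eta$ be as in Proposition 3.1, and put $\mu:=\psi\operatorname{vol}/z_s$, so that $F=Q$. By (2.2) and (2.4), we may choose $s_1\le h+\eta$ so that $\mu(B(x,1/\eta))\le\eta\varepsilon$. The proposition then provides $z\in B(x,1/\eta)$ with $|Q(z)-Q(x)|>\eta\varepsilon$.

On the ball of radius $\eta\varepsilon/(2nA)$ about $z$, we have $|Q-Q(x)|\ge\eta\varepsilon/2$. By Li and Yau (1986), the density of $X_1$ under $\mathbf P_x$ is at least $c(n,r)/v(x)$ on $B(x,r)$. With the Bishop–Gromov inequality, this bounds from below the probability that $X_1$ lies in that ball, in terms of $n,A,R,\varepsilon$ only. ∎

*Proof of Theorem 1.1.* Apply Lemma 4.1 with $\psi:=1$ and $A:=\max\{1,V(1)\}$, and let $s\downarrow h$. This gives
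$$P_1(\Theta^2)-\Theta^2\ge c_1\mathbf 1_{[\Theta>\varepsilon,\ \theta_R\le1-\varepsilon]}.$$
Evaluate at $X_k$, take expectations, and sum over $k\in\mathbb N$. The left side telescopes, so
$$\sum_{k\ge0}\mathbf P\bigl[\Theta(X_k)>\varepsilon,\ \theta_R(X_k)\le1-\varepsilon\bigr]\le1/c_1.$$
Hence a.s., for all rational $R,\varepsilon>0$, only finitely many of these events occur. Since $\Theta_\infty>0$ by Lemma 2.2, it follows that $\theta_R(X_k)\to1$ for every $R$. By Lemma 2.3, $\Theta_\infty=1$. ∎

Under the hypothesis of Theorem 1.2, $\Theta$ may vanish identically. We use $K_s(1/v)$ in its place. This function counts unit balls rather than volume, but it is still bounded.

**Lemma 4.2.** *We have $K_s(1/v)\le C$ for $h<s\le2h+3$.*

*Proof.* For $s\in[2h+1,2h+3]$, this follows from the last inequality of (2.2). By iteration and monotone convergence, it suffices to show that
$$\sup K_s\psi\le a:=\sup K_{s+2}\psi$$
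for all $s>h$ and all bounded $\psi\ge0$ of compact support. We may assume that $a>0$. Then $w:=(K_s\psi-a)^+$ has compact support. Testing (2.5) against $w$ gives $-\int|\nabla w|^2\ge s(s-h)\int w^2$, so $w=0$. ∎

The next lemma is a quantitative substitute for Lemma 2.2. It rests on a weighted estimate of the kind introduced by Agmon (1982).

**Lemma 4.3.** *Let $s\in(h,h+1]$, $\kappa:=s^2-h^2$ and $Q:=K_s(1/v)$. Suppose that $M$ is noncompact and $\lambda_0(M)\ge(h^2-\kappa)/4$. Then for every $\varepsilon>0$, a.s.*
$$\limsup_{T\to\infty}\frac1T\bigl|\{t\le T;\ Q(X_t)\le\varepsilon\}\bigr|\le C(\sqrt\varepsilon+\kappa).$$

*Proof.* Put $\phi:=v^{-1/2}$, which is locally Lipschitz and at least $V(1)^{-1/2}$. For a smooth bounded domain $D$ with exit time $T_D$, let
$$w_D(x):=\mathbf E_x\int_0^{T_D}\kappa e^{-\kappa t}\phi(X_t)\,dt.$$
This function vanishes off $D$ and solves $\Delta w_D=\kappa(w_D-\phi)$ in $D$. Hence $-w_D\Delta w_D\le\kappa(\phi^2-w_D^2)/2$ in $D$.

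Apply (2.6) and (2.7) with $f:=\cosh^{-s/2}d_x$:
$$\frac{s^2}4\int w_D^2\cosh^{-s-2}d_x\le\Bigl(\frac{s^2}4-\frac\kappa2-\lambda_0\Bigr)\int f^2w_D^2+\frac\kappa2\,z_sQ(x).$$
The first term on the right is at most 0 by hypothesis, and $\kappa z_s\le C$ by (2.4). As $D\uparrow M$, the functions $w_D$ therefore increase to a $C^2$ solution of $\Delta w=\kappa(w-\phi)$ on $M$ that satisfies
$$w\ge V(1)^{-1/2},\qquad\int_{B(x,1)}w^2\le CQ(x)\quad\text{for all }x.$$

Put $a:=\kappa\sup_{B(x,1)}\phi$, so that $a\le C\kappa\phi(x)$ by (2.2). On $B(x,1)$, we have $\Delta(w+a)\ge-(w+a)$. The mean value inequality [Li (2012), Chapter 14] says that a nonnegative $u$ with $\Delta u\ge-u$ on $B(x,1)$ satisfies $u(x)^2\le Cv(x)^{-1}\int_{B(x,1)}u^2$. Thus,
$$w\le C(\sqrt Q+\kappa)\,\phi\qquad\text{on }M.\tag{4.1}$$

By Itô's formula,
$$w(X_T)\exp\Bigl(\kappa\int_0^T\Bigl(\frac\phi w(X_t)-1\Bigr)dt\Bigr)$$
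is a nonnegative local martingale, so it is a.s. bounded in $T$. Since $w$ is bounded away from 0,
$$\limsup_{T\to\infty}\frac1T\int_0^T\frac\phi w(X_t)\,dt\le1\qquad\text{a.s.}$$
By (4.1), the integrand is at least $1/(C(\sqrt\varepsilon+\kappa))$ whenever $Q(X_t)\le\varepsilon$. ∎

*Proof of Theorem 1.2.* Choose $\varepsilon'\in(0,\varepsilon]$ so that $C\sqrt{\varepsilon'}\le\varepsilon/3$, where $C$ is the constant of Lemma 4.3. By Lemma 4.2, we may apply Lemma 4.1 to $\psi:=1/v$ with some $A=A(n)$ and with $\varepsilon'$ in place of $\varepsilon$. Choose $s\in(h,s_1)$ so that $\kappa:=s^2-h^2$ satisfies
$$\kappa<h^2,\qquad C\kappa\le\varepsilon/3,\qquad2A^2s(s-h)\le c_1\varepsilon/3.$$
Put $\delta:=\kappa/4$ and $Q:=K_s(1/v)$. Then $\lambda_0(M)>0$, so $M$ is noncompact.

For each $t\in[0,1)$, the variables $Q^2(X_{t+k+1})-P_1(Q^2)(X_{t+k})$, $k\in\mathbb N$, are bounded martingale differences, so their averages tend to 0 a.s. Telescoping and integrating over $t$, we obtain
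$$\frac1T\int_0^T\bigl(P_1(Q^2)-Q^2\bigr)(X_t)\,dt\to0\qquad\text{a.s.}$$
By Lemma 4.1, the times at which both $Q(X_t)>\varepsilon'$ and $\theta_R(X_t)\le1-\varepsilon'$ have upper density at most $\varepsilon/3$. By Lemma 4.3, the times at which $Q(X_t)\le\varepsilon'$ have upper density at most $2\varepsilon/3$. Every time at which $\theta_R(X_t)\le1-\varepsilon$ is of one of these two kinds. ∎

## 5. Bounded harmonic functions

The idea behind Theorem 1.3 is that along the Brownian path, $G$ is comparable to the hyperbolic Green function of the distance. The Martin kernel therefore dominates the exponential of a horofunction, and being minimal, it is determined by that horofunction.

Let $M$ be extremal, so that $X$ is transient. We use the following facts from Martin boundary theory; see Ancona (1990). Almost surely, $G(\cdot,X_t)/G(o,X_t)$ converges locally uniformly to a minimal positive harmonic function $k$ with $k(o)=1$. Up to null sets, $k$ generates the $\sigma$-field of shift-invariant events. On that $\sigma$-field, $d\mathbf P_x/d\mathbf P_o=k(x)$. Bounded harmonic functions are exactly the expectations of bounded invariant random variables.

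The Green function of $\mathbb H^n$ at distance $r$ is
$$\Gamma(r):=\int_r^\infty\frac{dt}{V'(t)}\sim ce^{-hr}\qquad(r\to\infty).$$
The convergence in the next lemma is an instance of the limit theorem of Naïm (1957). We include a proof, which also identifies the mean.

**Lemma 5.1.** *For each $x$, the limit $\Lambda(x):=\lim_{t\to\infty}\Gamma(d(x,X_t))/G(x,X_t)$ exists a.s. and lies in $[0,1]$. Moreover, $\mathbf E_x[\Lambda(x)]=\Theta(x)$.*

*Proof.* By Laplacian comparison, $\Delta\Gamma(d_x)=-\delta_x+\sigma$ for some measure $\sigma\ge0$. Testing against functions of $d_x$ and using (2.1) shows that the image of $\sigma$ under $d_x$ is $d(-\alpha_x)$. Hence $\sigma(M)=1-\Theta(x)$.

The function $G(x,\cdot)-\Gamma(d_x)$ is superharmonic, with Riesz measure $\sigma$. It is nonnegative by the minimum principle, and it is at most $G(x,\cdot)$. It is therefore the potential $G\sigma:=\int G(z,\cdot)\,\sigma(dz)$.

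We claim that for every finite measure $\nu$ and every $a>0$,
$$\mathbf P_x\bigl[\exists t>0\ \ G\nu(X_t)>aG(x,X_t)\bigr]\le\nu(M)/a.\tag{5.1}$$
Indeed, let $E$ be a compact subset of the open set $\{y\ne x;\ G\nu(y)>aG(x,y)\}$, and let $\xi$ be its equilibrium measure. Then
$$\mathbf P_x[X\text{ hits }E]=\int G(x,\cdot)\,d\xi\le\frac1a\int G\nu\,d\xi=\frac1a\int G\xi\,d\nu\le\frac{\nu(M)}a.$$
Exhausting the open set by compact sets proves (5.1).

Split $\sigma$ into its restrictions to $B(x,r)$ and to the complement. Apply the convergence of the Martin kernels to the first part and (5.1) to the second, and let $r\to\infty$. This gives
$$\frac{G\sigma(X_t)}{G(x,X_t)}\to\int\frac{k(z)}{k(x)}\,\sigma(dz)\qquad\mathbf P_x\text{-a.s.}$$
This event is invariant, so it holds a.s. from every starting point. Finally, $\mathbf E_x[k(z)/k(x)]=\mathbf E_o[k(z)]=1$, whence $\mathbf E_x[1-\Lambda(x)]=\sigma(M)$. ∎

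*Proof of Theorem 1.3.* The ratio $\Gamma(d(x,X_t))/\Gamma(d(o,X_t))$ eventually lies between two positive constants, and $G(x,X_t)/G(o,X_t)\to k(x)>0$. Hence, up to null sets, the invariant event $S:=[\Lambda(x)>0]$ does not depend on $x$.

By Lemma 5.1, $\mathbf P_x(S)\ge\Theta(x)$ for all $x$. Since $\mathbf P_{X_t}(S)\to\mathbf 1_S$ a.s., Lemma 2.2 shows that $S$ has probability 1. This proves the assertion about $G$.

It follows that for each $x$, a.s.
$$e^{-h(d(x,X_t)-d(o,X_t))}\sim\frac{\Gamma(d(x,X_t))}{\Gamma(d(o,X_t))}\to\frac{\Lambda(x)k(x)}{\Lambda(o)}\in(0,\infty).$$
Apply this on a countable dense set. Because distance functions are 1-Lipschitz, $d(\cdot,X_t)-d(o,X_t)$ converges locally uniformly to some $b$, and
$$\Lambda(o)e^{-hb}\le k.\tag{5.2}$$

The function $e^{-hb}$ is subharmonic, being the locally uniform limit of the functions $\Gamma(d(\cdot,X_t))/\Gamma(d(o,X_t))$. By (5.2) and the minimality of $k$, its least harmonic majorant is a positive multiple of $k$. As $k(o)=1$, this expresses $k$ as a measurable function of $b$. Thus $b$ generates the invariant $\sigma$-field, which gives the description of the bounded harmonic functions.

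Suppose, finally, that the law of $b$ has an atom. Then $k$ takes some value $k_0$ with $\mathbf P_o$-probability $\beta>0$. For all $x$, we have $\beta k_0(x)=\mathbf P_x[k=k_0]\le1$, so $k_0$ is bounded. However, by following minimal geodesics from $o$ to $X_t$, we see that $b$ takes the value $-r$ on the sphere of radius $r$ about $o$, for every $r$. By (5.2), $k$ is a.s. unbounded. This contradiction completes the proof. ∎
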